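\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
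\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\hac}{h_{\rm ac}}
\newcommand{\hcyc}{h_{\rm cyc}}

\begin{document}

\title[The graph of Frobenius and $p$-adic heights]{The graph of Frobenius and non-degeneracy of anticyclotomic $p$-adic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the rank of a matrix of canonical $p$-adic heights on an elliptic curve $E/\QQ$ with good ordinary reduction. The proof is a transcendence argument on the formal neighbourhood of the graph of Frobenius, and needs no complex multiplication. Three applications follow. First, if $E$ or its twist by an imaginary quadratic field $K$ has rank at most one, then the anticyclotomic height has the maximal rank conjectured by Mazur, for all such $K$ with at most one exception. This proves the conjecture of Mazur and Bertolini-Darmon on derived heights when the two ranks are $1$ and $2$. Second, the sign conjecture of Mazur and Rubin holds for every $E$ and $100\%$ of $K$, and a curve of rank two and root number $+1$ has infinitely many shadow lines. Third, the cyclotomic height is non-zero on every curve of rank at least two.
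\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
Let $E$ be an elliptic curve over $\QQ$ with good ordinary reduction at $p$. Schneider \cite{Sch} and Mazur and Tate \cite{MT} attached canonical $p$-adic height pairings to $E$, and their non-degeneracy governs the order of vanishing of $p$-adic $L$-functions. For curves with complex multiplication, Bertrand \cite{Ber} proved that a rational point of infinite order has non-zero cyclotomic height; see Rubin's appendix to \cite{AH} and Burungale and Disegni \cite{BuD} for consequences and extensions. Without complex multiplication, the results known to us concern particular curves or families and rest on congruences, as in Wuthrich \cite{Wut}.

Let $K$ be an imaginary quadratic field, and let $r^+$ and $r^-$ be the ranks of $E$ and of its twist by $K$. The anticyclotomic height $\hac$ on $E(K)$ has rank at most $2\min\{r^+,r^-\}$ for reasons of symmetry. Mazur \cite{Maz} conjectured that equality holds under the Heegner hypothesis, and Bertolini and Darmon \cite{BD95} extended the conjecture to their derived heights. Sano \cite{San} showed that the Heegner point main conjecture implies the $p$-adic Birch and Swinnerton-Dyer formula of \cite{BD96} up to a unit. Related results are due to Agboola and Castella \cite{AC} and to Castella and Sano \cite{CS}. Sano's formula reads $0=0$ unless a certain order of vanishing $\varrho$ takes its smallest possible value. That it does so is predicted by the conjecture of Mazur and Bertolini-Darmon, and is not addressed by the main conjecture.

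This paper is about these non-degeneracy questions. Our main result concerns the canonical local height at $p$ of independent algebraic points $P_1,\dots,P_r$ and $Q_1,\dots,Q_s$. It says that {\it the rank $d$ of the resulting $r\times s$ matrix satisfies}
$$\frac1{d+1}\le \frac1{r+1}+\frac1{s+1}$$
(see Theorem \ref{main}). In particular, a $2\times1$ matrix of heights never vanishes. There are three applications. They need no hypothesis on the Galois image of $E$ or on the splitting of $p$ in $K$, and only the statements on derived heights need finiteness of a Tate-Shafarevich group.

The first is that {\it $\hac$ has maximal rank if the larger of $r^+,r^-$ is at least $a(a+1)$, where $a$ is the smaller}. This covers every case with $a\le1$ except $r^+=r^-=1$, and {\it in that case, for given $E$ and $p$, at most one field $K$ is exceptional} (see Theorem \ref{anti}). We deduce that {\it the full conjecture of Mazur and Bertolini-Darmon holds when $\{r^+,r^-\}=\{1,2\}$}. There Sano's invariant is $\varrho=2$, and both sides of his formula are non-zero (see Theorem \ref{derived}).

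The second is that {\it the sign conjecture of Mazur and Rubin \cite{MR02}, \cite{MR03} holds whenever $E$ or its twist has rank at most one}. By a theorem of Smith, it therefore holds for every $E$ and $100\%$ of $K$ (see Theorem \ref{sign} and Corollary \ref{density}). For curves of rank two we prove that {\it shadow lines lie in $E(\QQ)\otimes\QQ_p$, and that each comes from at most five fields} (see Theorem \ref{shadow}). Their location and their infinitude were conjectured, and tested numerically, in \cite{BCLMN} and \cite{BCMR}.

The third is that {\it no point of infinite order lies in the kernel of the cyclotomic height on a curve of rank at least two} (see Theorem \ref{cyc}). We also show that {\it the two-variable $p$-adic regulator is non-zero when $r^+=r^-=1$}, unless possibly $E$ has complex multiplication by $K$ (see Theorem \ref{two}).

We do not prove the conjectures in all ranks. The inequality says nothing when $r=s=1$, so Schneider's conjecture in rank one remains open. So do Mazur's conjecture for $(r^+,r^-)=(3,2)$ and the non-degeneracy of second derived heights.

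\begin{remark}
A proof of the $p$-adic Schanuel conjecture was announced by OpenAI in December 2026 (see the account in \cite[\S 1]{Ble}). That statement concerns the exponential function of $\GG_m$, whereas heights are integrals of the third kind on $E$. We do not use it.
\end{remark}

\subsection{General idea}
Take $s=1$ and $d=0$. The point $Q_1$ defines an extension $G$ of $E$ by $\GG_m$, and the local height is a homomorphism $\lambda:G(\Qbar_p)\to\Qbar_p$. We are given $r$ independent algebraic points in its kernel. The tangent line to this kernel is not known to be algebraic, so the analytic subgroup theorem does not apply.

Consider functions of degree $L$ along $E$ and $LM$ along $\GG_m$. At combinations of the given points with coefficients at most $M$, their values have height about $T=LM^2$. Schneider's method on $G$ has $L^2M$ unknowns and $T$ conditions, and its zero estimate requires $M^r>L^2M$. So it needs $r\ge4$.

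We work instead on $G\times G$, with the analytic hypersurface
$$\lambda(g')=\alpha\lambda(g),$$
where $\alpha$ is the unit root of Frobenius. Since $\alpha$ is algebraic, the hypersurface is tangent to the algebraic plane $W=\{(\xi,\alpha\xi)\}$, along which we may differentiate. Since $\alpha$ is irrational, $W$ lies in no proper algebraic subgroup. The key point is that {\it the hypersurface continues along the whole graph of Frobenius in the special fibre}, which is a complete curve. Making a function small on it therefore costs $LT^2$ conditions, and not the $T^3$ suggested by its dimension. There are $L^4M^2$ unknowns, so we need $L>M^2$. The zero estimate requires $M^{2r}T^2>L^4M^2$, that is, $L<M^{r+1}$. Both can be met as soon as $r\ge2$.

Rank bounds of this shape for logarithms of algebraic numbers are due to Waldschmidt \cite{Wal81}. We also follow him \cite{Wal88} in combining many points with derivatives along an algebraic subspace. The graph of Frobenius plays the part that a period plays in his complex arguments. Counting sections on formal neighbourhoods is familiar from Bost \cite{Bost}, and Proposition \ref{continuation} is in the spirit of Serre-Tate theory as presented by Katz \cite{Katz}. The zero estimate is Philippon's \cite{Phi}. We reprove it because our polarization varies.

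\subsection{Notation}
Throughout, $E/\QQ$ has good ordinary reduction at the prime $p$. We fix an embedding $\Qbar\subset\Qbar_p$, and take the branch of $\log_p$ with $\log_p p=0$. Let $\alpha\in\ZZ_p^\times$ be the unit root of $X^2-a_pX+p$. It is an imaginary quadratic algebraic integer.

We write $\End(E)$ for the ring of endomorphisms over $\Qbar$, and $\hat e$ for the dual of an isogeny $e$. Points of $E(\Qbar)$ are called {\it independent} if they are linearly independent over $\End(E)$.

Let $\cP$ be the Poincar\'e bundle on $E\times E$, and $\cP_Q$ its restriction to $E\times\{Q\}$. The associated $\GG_m$-torsor $\cP^\times$ is a biextension. We write $[n,n']$ for multiplication by $n$ and $n'$ under its two partial group laws. Over a number field, $\cE$ denotes the identity component of the N\'eron model, and the biextension extends to $\cE\times\cE$ (see \cite[\S 1]{MT}).

Commutative group schemes, including tori, are written additively. A hat on a group scheme denotes its formal group.

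\section{A rank inequality}\label{sec main}

This section contains all the transcendence theory. The result is stated in \S\ref{sec statement}. The $p$-adic estimate is proved in \S\ref{sec frob}, the arithmetic estimate in \S\ref{sec arith} and the zero estimate in \S\ref{sec zero}. They are combined in \S\ref{sec proof}.

\subsection{The canonical logarithm}\label{sec statement}
The completion of $\cP^\times$ at the origin over $\ZZ_p$ is a biextension of $\widehat E\times\widehat E$ by $\widehat\GG_m$. As $E$ is ordinary, it has a unique trivialization $\chi$, which is a map to $\widehat\GG_m$ (see \cite[\S\S 1.9, 5.11]{MT}). For $x\in\cP^\times(\Qbar_p)$ choose $n\ge1$ and $e\in\ZZ$ such that $p^e\cdot[n,n]x$ lies in the completion, and set
$$\lambda(x):=n^{-2}\log_p\chi(p^e\cdot[n,n]x).$$
This is the canonical splitting of Mazur and Tate attached to $\log_p$. It is additive for both partial laws and commutes with $\Gal(\Qbar_p/\QQ_p)$. For $u\in\Qbar_p^\times$ it satisfies $\lambda(u\cdot x)=\log_pu+\lambda(x)$.

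\begin{theorem}\label{main}
Let $P_1,\dots,P_r$ and $Q_1,\dots,Q_s$ be two non-empty families of independent points of $E(\Qbar)$. Let $x_{ij}\in\cP^\times(\Qbar)$ be any point above $(P_i,Q_j)$. Then the rank $d$ of the matrix $(\lambda(x_{ij}))$ satisfies
$$\frac1{d+1}\le\frac1{r+1}+\frac1{s+1}.$$
In particular, $d\ge1$ if $rs\ge2$, and $d=s$ if $r\ge s(s+1)$.
\end{theorem}

No independence between the two families is assumed. The proof occupies the rest of this section, and we begin with some normalizations.

Let $k$ be a number field containing $\alpha$ over which all the points are defined. Let $v_0$ be the place given by our embedding, and $\cO$ the completed valuation ring, with uniformizer $\varpi$ and residue field $\FF$.

We may replace the $Q_j$ by non-zero multiples, changing the $x_{ij}$ accordingly. So we assume that $Q_j\in\cE(\cO_k)$ and $Q_j\equiv0\bmod\varpi$. The fibre product of the $\cP^\times_{Q_j}$ over $\cE$ is a smooth commutative group scheme $\cG$ over $\cO_k$, and there is an exact sequence
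$$0\to\bT\to\cG\xrightarrow{\pi}\cE\to0,\qquad\bT=\GG_m^s.$$
Let $G$ be its generic fibre. Its fibre over $\FF$ is $\bT\times E_\FF$. The trivialization above gives a homomorphism $\chi:\widehat\cG\to\widehat\bT$ over $\cO$. This is the identity on $\widehat\bT$, and reduces modulo $\varpi$ to the first projection.

Put $\gamma_i=(x_{i1},\dots,x_{is})\in G(k)$. We may replace $\gamma_i$ by a non-zero multiple, and may multiply the $x_{ij}$ by powers of $p$. So we assume that $P_i\in\cE(\cO_k)$, that $\gamma_i\in\cG(\cO)$, and that $\gamma_i\equiv0\bmod p^3$. The $i$-th row of our matrix is then $\log_\bT\chi(\gamma_i)\in p^3\cO^s$. Let $b_1,\dots,b_d$ be a basis of the saturation in $\cO^s$ of the module spanned by the rows. Let $\Gamma$ be the group generated by the $\gamma_i$.

Let $\cL=\cO_\cE(3[0])$, and let $\cA$ be the pull-back of $\cL\boxtimes\cL$ to $\cG^2$. Choose $\xi_0,\dots,\xi_s\in\Lie(\cG)$ forming a basis of $\Lie(G)$. The invariant vector fields
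$$D_i=(\xi_i,\alpha\xi_i)\qquad(0\le i\le s)$$
on $\cG^2$ are defined over $\cO_k$. They span a subspace $W\subset\Lie(G^2)$.

For a section $F$ of $\cA^L$ and $t\in\ZZ_{\ge0}^{s+1}$, we compute $D^tF$ in a local frame, and write $|t|=\sum t_i$. If all derivatives of smaller order vanish at $\gamma$, then $D^tF(\gamma)$ is a well-defined element of the fibre of $\cA^L$. Implied constants depend only on the data fixed so far and on the metrics fixed in \S\ref{sec arith}.

\subsection{The graph of Frobenius}\label{sec frob}
In this subsection we work over $\cO$. Let $\phi$ be the Frobenius endomorphism of $E_{\FF_p}$. Put
$$\cX=\cG\times\cE\times\GG_a^d,\qquad B=\{(0,x,\phi x,0)\}\subset\bT\times E_\FF\times E_\FF\times\GG_a^d=\cX_\FF.$$
Let $\cI\subset\cO_\cX$ be the ideal of the curve $B$. For $U\ge1$, let $Y\subset\cX$ be the closed subscheme defined by $\cI^U$. It is a scheme over $R=\cO/\varpi^U$.

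\begin{proposition}\label{continuation}
There is an $R$-morphism $\theta:Y\to\cG$ with $\pi\theta(g,y,w)=y$ that has the following property. If $S$ is an $R$-algebra and $(g,y,w)\in Y(S)$ is congruent to the origin modulo $\varpi$, then so is $\theta(g,y,w)$, and
$$\chi(\theta(g,y,w))=\alpha\chi(g).$$
\end{proposition}

\begin{proof}
Let $E'$ be the quotient of $E_{\ZZ_p}$ by $\widehat E[p^U]$. Let $\eta:E'\to E_{\ZZ_p}$ be the isogeny induced by multiplication by $p^U$. It is \'etale, and its kernel $C$ is the \'etale quotient of $E[p^U]$. Fix an integer $a\equiv\alpha\bmod p^U$. The Frobenius endomorphism $\phi'$ of $E'_{\FF_p}$ satisfies $\eta\phi'=\phi\eta$, and acts on $C$ as multiplication by $a$.

The dual isogeny $\hat\eta$ is a composite of $U$ isogenies of degree $p$ that are inseparable modulo $p$. For $j\ge1$, each of them sends a point that is zero modulo $\varpi^j$ to a point that is zero modulo $\varpi^{j+1}$. Hence all the $\hat\eta(Q_j)$ vanish modulo $\varpi^U$, and the extension $\eta^*\cG$ splits over $R$. In other words, there is a homomorphism
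$$\psi:E'_R\to\cG_R\quad\text{with}\quad\pi\psi=\eta.$$

The homomorphism $\chi\psi:\widehat{E'}_R\to\widehat\bT_R$ is zero modulo $\varpi$, because every homomorphism $E'_\FF\to\bT$ is zero. For any $R$-algebra $S$, the multiplicative group $1+\varpi S$ is killed by $p^U$. So $\chi\psi$ is killed by $p^U$. As $\widehat{E'}$ is $p$-divisible, we get $\chi\psi=0$.

Let $Y_1$ and $Y_2$ be the $C$-torsors over $Y$ obtained by pulling back $\eta$ along $\pi(g)$ and along $y$. Over $B$, the endomorphism $\phi'$ gives a morphism $f:Y_1\to Y_2$ with $f(z+c)=f(z)+ac$ for $c\in C$. The torsors are \'etale and $Y$ is a nilpotent thickening of $B$. So $f$ extends uniquely over $Y$, with the same equivariance.

A point $z$ of $Y_1$ is a point $(g,y,w)$ of $Y$ together with $x'\in E'$ such that $\eta(x')=\pi(g)$. Then $f(z)$ provides $y'\in E'$ with $\eta(y')=y$. Set
$$\theta(z)=\psi(y')+a\bigl(g-\psi(x')\bigr).$$
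The second term lies in $\bT$, so $\pi\theta(z)=y$. Replacing $z$ by $z+c$ changes $\theta(z)$ by $\psi(ac)-a\psi(c)=0$. Hence $\theta$ descends to $Y$.

Finally, suppose that $(g,y,w)\equiv0\bmod\varpi$. Since $\eta$ is \'etale, we may take $x'\equiv0$. Then $y'\equiv\phi'(0)=0$. Thus $\theta(z)\equiv0$, and $\chi\psi=0$ gives $\chi(\theta(z))=a\chi(g)=\alpha\chi(g)$.
\end{proof}

\begin{proposition}\label{small}
For all $L,U\ge1$ there is a subgroup of $H^0(\cG^2,\cA^L)$ of index at most $\exp(O(LU^{s+d+2}))$ whose elements $F$ satisfy
$$|D^tF(\gamma,\gamma')|\le|\varpi|^U|p|^{-2|t|}\qquad\text{for all $\gamma,\gamma'\in\Gamma$ and all $t$}.$$
Here the derivatives are computed in a frame near the origin of the special fibre.
\end{proposition}

\begin{proof}
The series $\mathbf e(w)=\exp_\bT(p^2\sum w_ib_i)$ is integral, is congruent to the origin modulo $p$, and is a polynomial modulo $\varpi^U$. So it defines a morphism $\GG_{a,R}^d\to\bT_R$. Define
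$$\Theta:Y\to\cG^2,\qquad(g,y,w)\mapsto\bigl(g,\ \theta(g,y,w)+\mathbf e(w)\bigr).$$
Our subgroup consists of the $F$ with $\Theta^*F=0$.

We first bound its index. The curve $B$ is a subgroup of codimension $s+d+1$ in the algebraic group $\cX_\FF$, so its conormal bundle there is trivial. Therefore $\cI/\cI^2$ is an extension of $\cO_B^{s+d+1}$ by $\cO_B\varpi$. As $\cX$ and $B$ are regular, $\cI^i/\cI^{i+1}$ is the $i$-th symmetric power of $\cI/\cI^2$. So $\cO_Y$ is a successive extension of at most $U^{s+d+2}$ copies of $\cO_B$. The bundle $\Theta^*\cA^L$ has degree $3(p+1)L$ on the elliptic curve $B$. Hence $H^0(Y,\Theta^*\cA^L)$ has length at most $3(p+1)LU^{s+d+2}$, as required.

Now suppose that $\Theta^*F=0$, and let $\gamma,\gamma'\in\Gamma$. By the choice of the $b_i$, there is $w\in p\cO^d$ with $\chi(\gamma')=\alpha\chi(\gamma)+\mathbf e(w)$. Over $\cO[[z_0,\dots,z_s]]$ consider the points
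$$g=\gamma+\exp_\cG\Bigl(p^2\sum z_i\xi_i\Bigr),\qquad g'=\gamma'+\exp_\cG\Bigl(p^2\alpha\sum z_i\xi_i\Bigr).$$
They are integral and congruent to the origin modulo $p$, and $\chi(g')=\alpha\chi(g)+\mathbf e(w)$.

The point $(g,\pi g',w)$ of $\cX$ is congruent to the origin modulo $\varpi$, so its reduction modulo $\varpi^U$ lies in $Y$. By Proposition \ref{continuation}, its image under $\Theta$ is $(g,g'')$ with $\pi g''=\pi g'$ and $\chi(g'')=\chi(g')$. Thus $g''=g'$, and $F(g,g')\equiv0\bmod\varpi^U$. The coefficient of $z^t$ in $F(g,g')$ is $p^{2|t|}D^tF(\gamma,\gamma')/t!$, and the estimate follows.
\end{proof}

\subsection{Sections of small height}\label{sec arith}
At finite places our line bundles carry the norms given by their models. At infinite places we fix a smooth metric on $\cL$, and give $\cP$ its canonical metric, which is compatible with both partial laws. For $m\in\ZZ^s$ put $Q_m=\sum m_jQ_j$. The isomorphism $\cP_{Q_m}\simeq\bigotimes\cP_{Q_j}^{m_j}$ is then integral and isometric.

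A section of $\cL^L\otimes\cP_{Q_m}^{-1}$ on $\cE$ is the same as a section of $\pi^*\cL^L$ on $\cG$ of weight $m$ for $\bT$. For integers $L\ge1$ and $M\ge2$ put
$$T=LM^2,\qquad V=\bigoplus_{\max|m_j|\le LM}H^0(E_k,\cL^L\otimes\cP_{Q_m}^{-1}).$$
Then $\dim V=3L(2LM+1)^s$, and $V\otimes V\subset H^0(G^2,\cA^L)$.

\begin{lemma}\label{basis}
Each summand of $V$ has a basis of sections that extend over $\cE$ and have supremum norm at most $\exp(O(T))$ at every infinite place.
\end{lemma}

\begin{proof}
First let $L=1$. The spaces $H^0(E,\cL\otimes\cP_Q^{-1})$ form a vector bundle as $Q$ varies in $E$. Its twist by some $\cL^b$ is generated by global sections. So there are finitely many sections $\Phi_i$ of $(\cL\boxtimes\cL^b)\otimes\cP^{-1}$ whose restrictions to $E\times\{Q\}$ span the space of sections, for every $Q$. After scaling, they extend over $\cE\times\cE$.

The hermitian line bundle $Q_m^*\cL^b$ on $\Spec\cO_k$ has degree $O(M^2)$, because this degree is a Weil height of $Q_m$. By Minkowski's theorem, its dual has a non-zero section $e_m$ with all archimedean norms at most $\exp(O(M^2))$. The sections $e_m\Phi_i(\cdot,Q_m)$ contain the required basis.

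In general, $m$ is a sum of $L$ integer vectors with entries at most $M$ in absolute value. For two line bundles of degree at least three on an elliptic curve, multiplication of global sections is surjective \cite[Theorem 6]{Mum}. So the products of $L$ of the sections just constructed span the summand of weight $m$.
\end{proof}

Let $F_1,\dots,F_N$ be the resulting basis of $V\otimes V$. Put $n=\dim G^2=2s+2$ and
$$\Sigma=\Bigl\{\Bigl(\sum n_i\gamma_i,\sum n_i'\gamma_i\Bigr):0\le n_i,n_i'\le M\Bigr\}\subset\Gamma^2.$$
We write $\Sigma(i)$ for the set of sums of $i$ elements of $\Sigma$, with $\Sigma(0)=\{0\}$.

\begin{lemma}\label{liouville}
Let $F=\sum c_iF_i$ with $c_i\in\ZZ$ and $|c_i|\le e^T$. Let $\gamma\in\Sigma(n)$ and $|t|\le nT$. Suppose that $\delta=D^tF(\gamma)$ is non-zero, and that all derivatives along $W$ of smaller order vanish at $\gamma$. Then
$$\log\|\delta\|_{v_0}\ge-O(T\log T).$$
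\end{lemma}

\begin{proof}
Let $v$ be a finite place. Each $\gamma_i$ is the sum of a point of $\bT(k_v)$ and a point of $\cG(\cO_{k_v})$, and the first can be taken to be zero for almost all $v$. Accordingly $\gamma=u+\gamma^0$ with $\gamma^0$ integral, where $u$ is a combination of fixed points of $\bT^2(k_v)$ with coefficients $O(M)$. The weights occurring in $F$ are at most $LM$. So translation by $u$ multiplies each weight component of $F$ by a scalar of absolute value at most $\exp(C_vT)$, where $C_v=0$ for almost all $v$. The $D_i$ preserve integral functions, so $\log\|\delta\|_v\le C_vT$.

Let $v$ be an infinite place. The logarithms of the norms of the $s$ components of a point define a homomorphism $G(\CC)\to\mathbb R^s$. Its values are $O(M)$ on both coordinates of the points $\gamma+\exp(\sum z_iD_i)$ with $z$ in a fixed small polydisc. By Lemma \ref{basis}, we have $\|F\|_v\le\exp(O(T))$ at these points. By compactness of $E(\CC)^2$, the bundle $\cA$ has a holomorphic frame there whose norm lies between two positive constants. Cauchy's inequality gives $\|\delta\|_v\le t!\exp(O(T))=\exp(O(T\log T))$.

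The sum of all the $\log\|\delta\|_v$, weighted by the local degrees, is minus the degree of the hermitian line bundle $\pi(\gamma)^*(\cL\boxtimes\cL)^L$. This degree is $O(LM^2)$, and the lemma follows.
\end{proof}

\subsection{A zero estimate}\label{sec zero}
In this subsection we work over $\Qbar$. Let $X$ be the equivariant compactification of $G^2$ as a $(\mathbb P^1)^{2s}$-bundle over $E^2$. Let $\Delta$ be its boundary divisor, and extend $\cA$ to $X$ by pull-back. Put
$$\cN=\cO_X(LM\Delta)\otimes\cA^L,\qquad\text{so that}\qquad H^0(X,\cN)=V\otimes V.$$
The bundles $\cO_X(j\Delta)\otimes\cA$ are generated by global sections for all $j\ge0$, because each $\cL\otimes\cP_Q^{-1}$ is. So $\Delta$ is nef and $\cN$ is generated by global sections. As $\Delta$ is relatively ample, $\cN$ is ample. Counting sections of its powers gives $\deg_\cN X=O(L^2(LM)^{2s})$.

\begin{lemma}\label{philippon}
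Suppose that a non-zero $F\in V\otimes V$ vanishes to order greater than $nT$ along $W$ at every point of $\Sigma(n)$. Then there is a connected algebraic subgroup $H\subsetneq G^2$ such that
$$\binom{T+w}{w}\cdot\#\bigl((\Sigma+H)/H\bigr)\cdot\deg_\cN\overline H\le2^n\deg_\cN X,$$
where $w=\dim W/(W\cap\Lie H)$.
\end{lemma}

\begin{proof}
For $g\in G^2$ and $j\ge0$, let $J(g,j)$ be the ideal sheaf on $G^2$ generated by the derivatives along $W$ of order at most $j$ of $x\mapsto F(x+g)$. We claim that it is generated by global sections of $\cN^2$ on $X$. The divisor $\Delta$ is invariant under translation, and $\cL$ satisfies the parallelogram law. So for any $F'\in H^0(X,\cN)$, the product $F(x+h)F'(x-h)$ is a family of sections of $\cN^2$ in $x$, defined for $h$ near $g$ after a choice of frame. Take its derivatives in $h$ along $W$ of order at most $j$, at $h=g$. We can choose $F'$ non-zero at any given point, so Leibniz's rule shows that these sections generate $J(g,j)$.

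For $0\le i\le n$, let $Z_i$ be the common zero set of the $J(g,iT)$ with $g\in\Sigma(i)$. Then $G^2\ne Z_0\supset Z_1\supset\dots\supset Z_n\ni0$. So $\dim Z_i=\dim Z_{i+1}$ for some $i<n$. Let $Z$ be an irreducible component of $Z_{i+1}$ of this dimension, and let $H$ be the identity component of its stabilizer. Put
$$J=\sum_{z\in Z,\ g\in\Sigma(i)}J(z+g,iT).$$
The zero set of $J$ is $\{x:x+Z\subset Z_i\}$. For such $x$, the translate $x+Z$ is one of the finitely many components of $Z_i$. So the zero set is a finite union of cosets of $H$.

Let $\gamma\in\Sigma$. Since $H+Z\subset Z_{i+1}$, all local sections of $J$ vanish to order greater than $T$ along $W$ on $\gamma+H$. Choose $w$ vector fields in $W$ that are independent modulo $\Lie H$, and functions $y_1,\dots,y_w$ vanishing on $\gamma+H$ whose differentials are dual to them. Adjoin to $J$, one at a time and in order of decreasing degree, the monomials in the $y_j$ of degree at most $T$. Each step enlarges the ideal at the generic point of $\gamma+H$, as one sees by applying the corresponding derivative. So $J$ has colength at least $\binom{T+w}w$ there.

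Finally, take $n-\dim H$ general sections of $\cN^2$ lying in $J$. They intersect properly on $G^2$. Their intersection contains each coset $\gamma+H$ with multiplicity at least the colength of $J$. The components lying in the boundary, discarded at each step, have positive degree. So B\'ezout's theorem bounds the total degree with respect to $\cN^2$ by $2^n\deg_\cN X$ (compare \cite[Proposition 2.3]{Fal}). All cosets of $H$ have the same degree, and the lemma follows.
\end{proof}

\begin{proposition}\label{zero}
Under the assumption of Lemma \ref{philippon}, we have $M^{2r+2}=O(L^{s+1})$.
\end{proposition}

\begin{proof}
Let $H$ be as in the lemma, and put $a=\dim\pi(H)$, where $\pi(H)\subset E^2$. Let $\Xi\subset\ZZ^s\times\ZZ^s$ be the group of characters of $\bT^2$ that are trivial on $H\cap\bT^2$, and let $c$ be its rank. The general fibres of $\overline H\to\pi(H)$ have dimension $2s-c$, so $\cA^a\cdot\Delta^{2s-c}\cdot\overline H\ge1$. As $\cA$ and $\Delta$ are nef, $\deg_\cN\overline H\ge L^a(LM)^{2s-c}$. The lemma therefore gives
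\begin{equation}\label{obstruction}
T^w\cdot\#\bigl((\Sigma+H)/H\bigr)=O\bigl(L^{2-a}(LM)^c\bigr).
\end{equation}

For $(m,m')\in\Xi$, the subgroup $H$ splits the push-out of $G^2$ by $(m,m')$ over $\pi(H)$. So $\cP_{Q_m}\boxtimes\cP_{Q_{m'}}$ is trivial on $\pi(H)$. If $a=2$, this forces $c=0$ and $H=G^2$, which is excluded. If $a=1$, then $\pi(H)$ is the image of $(e,e'):E\to E^2$ for some $e,e'\in\End(E)$, and $\hat eQ_m+\hat e'Q_{m'}=0$. The independence of the $Q_j$ then gives
\begin{equation}\label{relation}
m_je+m_j'e'=0\qquad(1\le j\le s).
\end{equation}
There are three cases.

(i) Suppose that $a=0$. Then $H$ is a torus, and $W\cap\Lie H$ consists of the $(\xi,\alpha\xi)$ with $\xi\in\Lie\bT$ killed by $m+\alpha m'$ for all $(m,m')\in\Xi$. The map $(m,m')\mapsto m+\alpha m'$ is injective. So its image spans a $\QQ(\alpha)$-space of dimension at least $c/2$, and $w\ge1+c/2$. Moreover $\Sigma$ injects into $G^2/H$. Thus (\ref{obstruction}) gives $M^{2r+2}=O(L^{1+c/2})$, and $c\le2s$.

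(ii) Suppose that $a=1$ and that $e,e'$ are linearly dependent over $\ZZ$. We may take them to be integers. As $\alpha$ is irrational, $W\cap\Lie H$ has the same description as in (i). By (\ref{relation}), each element of $\Xi$ has the form $(e'\mu,-e\mu)$ with $\mu\in\QQ^s$, and then $m+\alpha m'=(e'-\alpha e)\mu$. So $w=1+c$, and (\ref{obstruction}) gives $M^{c+2}=O(1)$.

(iii) Suppose that $a=1$ and that $e,e'$ are linearly independent over $\ZZ$. Then $c=0$ by (\ref{relation}). A point $(P,P')$ of $\pi(H)$ satisfies $e'P=eP'$. So the independence of the $P_i$ shows that $\Sigma$ injects into $G^2/H$. Thus (\ref{obstruction}) gives $M^{2r}=O(L)$.

Since $r,s\ge1$, the claim holds in each case.
\end{proof}

\subsection{Proof of the rank inequality}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the inequality fails. Then $(r+1)(s-d)>(s+1)(d+1)$, so we can choose real numbers $\ell$ and $\epsilon>0$ with
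$$\ell(s-d)>2(d+1)+\epsilon(s+d+2),\qquad\ell(s+1)<2(r+1).$$
Let $M$ be large, and put $L=\lceil M^\ell\rceil$ and $U=\lceil TM^\epsilon\rceil$.

We have $N\ge L^2(LM)^{2s}$, so $TN\ge L^{2s+3}M^{2s+2}$. On the other hand,
$$LU^{s+d+2}=O\bigl(L^{s+d+3}M^{2s+2d+4+\epsilon(s+d+2)}\bigr).$$
By the first condition on $\ell$, this is $o(TN)$. There are more than $e^{TN}$ sections $\sum c_iF_i$ with integers $0\le c_i\le e^T$. So two of them lie in the same coset of the subgroup in Proposition \ref{small}. Their difference is a non-zero section $F$ to which both Proposition \ref{small} and Lemma \ref{liouville} apply.

Let $\gamma\in\Sigma(n)$. Suppose that some derivative of $F$ along $W$ of order at most $nT$ is non-zero at $\gamma$, and take one of least order, say $\delta$. Then
$$-O(T\log T)\le\log\|\delta\|_{v_0}\le U\log|\varpi|+O(T).$$
This is impossible for large $M$, because $U\ge TM^\epsilon$ and $\log T=O(\log M)$. So $F$ vanishes to order greater than $nT$ along $W$ on $\Sigma(n)$. Proposition \ref{zero} now gives $M^{2r+2}=O(M^{\ell(s+1)})$, which contradicts the second condition on $\ell$.

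The last two assertions follow by substituting $d=0$ and $d\le s-1$ in the inequality.
\end{proof}

\section{A conjecture of Mazur and Bertolini-Darmon}

We now apply Theorem \ref{main} to global heights. We first express them through $\lambda$, then treat the anticyclotomic height, and then its derived versions.

\subsection{Height pairings}
Let $K$ be an imaginary quadratic field, and let $\sigma$ be a complex conjugation on $\Qbar$. Let $E(K)^\pm$ be the subgroups of $E(K)$ on which $\sigma$ acts by $\pm1$, and let $r^\pm$ be their ranks.

To a continuous character $\rho$ of the id\`ele class group of $K$ with values in $\QQ_p$, Mazur and Tate \cite[\S 3]{MT} attach a symmetric pairing $h_\rho$ on $E(K)$. We write $\hcyc$ and $\hac$ for the pairings given by a non-zero cyclotomic and a non-zero anticyclotomic character. We extend them $\QQ_p$-linearly.

\begin{lemma}\label{local global}
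There are $c_K,c_K'\in\Qbar_p^\times$ with the following property. For $P\in E(K)^\varepsilon$ and $Q\in E(K)^{\varepsilon'}$, there is $x\in\cP^\times(\Qbar)$ above $(P,Q)$ such that
$$\bigl(\hcyc(P,Q),\hac(P,Q)\bigr)=\begin{cases}(c_K\lambda(x),\,0)&\text{if }\varepsilon=\varepsilon',\\(0,\,c_K'\lambda(x))&\text{if }\varepsilon\ne\varepsilon'.\end{cases}$$
\end{lemma}

\begin{proof}
The map $[n,n]$ is surjective on each fibre over $\Qbar$ and multiplies $\lambda$ by $n^2$. So we may replace $P$ and $Q$ by non-zero multiples. As the class group of $K$ is finite, we may then assume that $P,Q\in\cE(\cO_K)$ and that there is a point $x\in\cP^\times(\cO_K)$ above $(P,Q)$.

By definition, $h_\rho(P,Q)$ is the sum over all places $v$ of the canonical $\rho_v$-splittings evaluated at $x$. These vanish at infinity. They also vanish at finite $v\nmid p$, since $\rho_v$ is unramified and $x$ is integral. For $v\mid p$, the restriction of $\rho_v$ to the units is $t_v\circ\log_p$ for a linear form $t_v:K_v\to\QQ_p$. The local term is then $t_v(\lambda(x))$, with $\lambda$ computed over $K_v$ (see \cite[\S 1.9]{MT}).

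The linear form $\sum_{v\mid p}t_v$ on $K\otimes\QQ_p$ is a combination, with coefficients $c_1,c_2\in\Qbar_p$, of the two embeddings of $K$. As $\lambda$ is Galois equivariant, we obtain
$$h_\rho(P,Q)=c_1\lambda(x)+c_2\lambda(\sigma x).$$
Here $c_1=c_2\ne0$ in the cyclotomic case, and $c_1=-c_2\ne0$ in the anticyclotomic case. This is so whether or not $p$ splits in $K$.

The points $\sigma x$ and $[\varepsilon,\varepsilon']x$ are integral and lie above the same point of $\cE\times\cE$. So they differ by a unit of $\cO_K$, which is a root of unity. Hence $\lambda(\sigma x)=\varepsilon\varepsilon'\lambda(x)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{independent}
Points of $E(\Qbar)$ that are linearly independent over $\ZZ$, and on which $\sigma$ acts by one and the same sign, are independent.
\end{lemma}

\begin{proof}
We may assume that $\End(E)\otimes\QQ=\QQ(\vartheta)$ with $\vartheta^2<0$. Then $\sigma$ anticommutes with $\vartheta$. Applying $\sigma$ to a relation $\sum a_iP_i+\vartheta\sum b_iP_i=0$ with $a_i,b_i\in\ZZ$ shows that both sums are torsion.
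\end{proof}

\subsection{The rank of the anticyclotomic height}
By Lemma \ref{local global}, both $E(K)^+$ and $E(K)^-$ are isotropic for $\hac$. So the rank of $\hac$ is twice the rank $d$ of the pairing between them. We say that $\hac$ has {\it maximal rank} if $d=\min\{r^+,r^-\}$.

\begin{theorem}\label{anti}\
\begin{itemize}
\item[(i)] Put $a=\min\{r^+,r^-\}$. If $\max\{r^+,r^-\}\ge a(a+1)$, then $\hac$ has maximal rank. In particular, this holds if $a\le1$ and $(r^+,r^-)\ne(1,1)$.
\item[(ii)] Suppose that $E(\QQ)$ has rank one. Then $\hac$ is non-degenerate for all fields $K$ with $r^-=1$, with at most one exception.
\end{itemize}
\end{theorem}

\begin{proof}
(i) We may assume that $a\ge1$. Take maximal $\ZZ$-linearly independent families in $E(K)^+$ and $E(K)^-$. By Lemmas \ref{local global} and \ref{independent}, Theorem \ref{main} applies to the matrix of $\hac$ on these families. Its inequality is symmetric in $r$ and $s$, so $d=a$.

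(ii) Suppose that $K_1\ne K_2$ are both exceptional. Take points of infinite order $P\in E(\QQ)$ and $Q_j\in E(K_j)^-$. The Galois group acts on $Q_1$ and $Q_2$ through distinct characters, and $\sigma$ acts on both by $-1$. So they are independent. By Lemma \ref{local global}, there are algebraic points $x_j$ above $(P,Q_j)$ with $\lambda(x_1)=\lambda(x_2)=0$. This contradicts Theorem \ref{main} for $r=1$ and $s=2$.
\end{proof}

\begin{remark}
The exception in (ii) can occur. Suppose that $E$ has complex multiplication by $K$, and let $\vartheta$ be as above. Then $\hac(P,\vartheta P)=\hac(\hat\vartheta P,P)=-\hac(P,\vartheta P)$, so this height is zero. In particular, Theorem \ref{main} cannot be improved to $d\ge1$ when $r=s=1$.
\end{remark}

\subsection{Derived heights}
In this subsection only, we place ourselves in the setting of \cite[\S 3]{San}.

\begin{hypothesis}\label{hyp}
The prime $p$ is odd and unramified in $K$, and every prime of bad reduction splits in $K$. Moreover $E(K)[p]=0$, and the $p$-primary Tate-Shafarevich group of $E/K$ is finite.
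\end{hypothesis}

Let $\Lambda$ be the anticyclotomic Iwasawa algebra, $I$ its augmentation ideal, and $\TT$ the anticyclotomic deformation of the Tate module. Let $\tau_k$ be the rank of the cokernel of the $k$-th derived Bockstein map of the Selmer complex of $\TT$, and put $\tau_0=r^++r^-$. The conjecture of Mazur and Bertolini-Darmon takes the following form (see \cite[Conjecture 3.8]{AC} and \cite[Remark 3.4]{San}).

\begin{conjecture}\label{MBD}
We have $\tau_1=|r^+-r^-|$, and $\tau_k=1$ for $k\ge2$.
\end{conjecture}

We shall use four known facts.
\begin{itemize}
\item[(a)] The integer $r^++r^-$ is odd \cite{Nek01}. The first Bockstein map induces $\hac$ up to a non-zero constant, so $\tau_1$ is the dimension of the kernel of $\hac$ (see \cite[\S 11.3]{Nek} and \cite[\S 3.2]{San}).
\item[(b)] The sequence $\tau_k$ is non-increasing, is equal to $1$ for large $k$, and
$$\widetilde H^2_f(K,\TT)_I\simeq\Lambda_I\oplus\bigoplus_{k\ge1}(\Lambda_I/I^k\Lambda_I)^{\tau_{k-1}-\tau_k}$$
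(see \cite[Lemma 2.6, Proposition 2.10 and \S 3.3]{San}).
\item[(c)] Let $\varrho$ be the length of the torsion submodule of this module, and put $\nu=2(\max\{r^+,r^-\}-1)$. The derived regulator ${\rm Reg}^{\rm BD}$ of \cite[Definition 3.5]{San} is non-zero if and only if $\varrho=\nu$.
\item[(d)] Let $\cL^{\rm BD}$ be the element built from Heegner points in \cite[\S 3.3]{San}. The Heegner point main conjecture implies that $\cL^{\rm BD}$ vanishes to order at least $\nu$. It also implies that its image modulo $I^{\nu+1}$ is a non-zero scalar multiple of ${\rm Reg}^{\rm BD}$ \cite[Theorem 3.10]{San}.
\end{itemize}

\begin{theorem}\label{derived}
Assume Hypothesis \ref{hyp}.
\begin{itemize}
\item[(i)] If $\min\{r^+,r^-\}\le1$, then $\tau_1=|r^+-r^-|$.
\item[(ii)] If $\{r^+,r^-\}=\{1,2\}$, then Conjecture \ref{MBD} is true. Moreover
$$\widetilde H^2_f(K,\TT)_I\simeq\Lambda_I\oplus(\Lambda_I/I\Lambda_I)^2\qquad\text{and}\qquad{\rm Reg}^{\rm BD}\ne0.$$
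\item[(iii)] In case (ii), the Heegner point main conjecture implies that $\cL^{\rm BD}$ vanishes to order exactly two.
\end{itemize}
\end{theorem}

\begin{proof}
By (a), the pair $(r^+,r^-)$ is not $(1,1)$, so (i) follows from Theorem \ref{anti}(i). In case (ii) we get $\tau_0=3$ and $\tau_1=1$. Then (b) gives $\tau_k=1$ for all $k\ge1$, together with the stated isomorphism. Thus $\varrho=2=\nu$, and the remaining claims follow from (c) and (d).
\end{proof}

\begin{remark}
The main conjecture in (iii) is a theorem of Burungale, Castella and Kim \cite{BCK} under the conditions listed in \cite[Corollary 3.11]{San}.
\end{remark}

\section{Conjectures of Mazur and Rubin}

In this section we locate the anticyclotomic universal norms, and study how they vary with $K$.

\subsection{The sign conjecture}
Let $K_n$ be the $n$-th layer of the anticyclotomic $\ZZ_p$-extension of $K$, and put
$$\mathcal U_K=\QQ_p\otimes_{\ZZ_p}\bigcap_{n\ge0}N_{K_n/K}(E(K_n)\otimes\ZZ_p).$$
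This space lies in the kernel of $\hac$ by \cite[Proposition 4.5.2]{MT}. Under the Heegner hypothesis, and if the $p$-primary Tate-Shafarevich groups over the $K_n$ are finite, it is a line (see \cite[Corollary 4.4]{MR03}). We state the sign conjecture \cite[Conjecture 5]{MR02} in the form used in \cite{BCMR}.

\begin{conjecture}\label{sign conj}
If $r^\varepsilon>r^{-\varepsilon}$, then $\mathcal U_K\subset E(K)^\varepsilon\otimes\QQ_p$.
\end{conjecture}

\begin{theorem}\label{sign}
Conjecture \ref{sign conj} is true if $r^\varepsilon\ge r^{-\varepsilon}(r^{-\varepsilon}+1)$. In particular, it is true whenever $E$ or its twist by $K$ has rank at most one.
\end{theorem}

\begin{proof}
By Theorem \ref{anti}(i), no non-zero element of $E(K)^{-\varepsilon}\otimes\QQ_p$ is orthogonal to $E(K)^\varepsilon$. Both eigenspaces are isotropic, so the kernel of $\hac$ lies in $E(K)^\varepsilon\otimes\QQ_p$.
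\end{proof}

\begin{corollary}\label{density}
Fix $E$ and $p$, and order imaginary quadratic fields by discriminant. For a set of fields $K$ of density one, $\hac$ has maximal rank and Conjecture \ref{sign conj} is true. The same holds among the fields satisfying the Heegner hypothesis.
\end{corollary}

\begin{proof}
Smith \cite{Smi} has proved that $100\%$ of the quadratic twists of any elliptic curve over $\QQ$ have $2^\infty$-Selmer corank at most one. Both families of fields in the statement have positive density, so $r^-\le1$ for $100\%$ of the fields in each. Now apply Theorems \ref{anti} and \ref{sign}.
\end{proof}

\subsection{Shadow lines}
Suppose that $E(\QQ)$ has rank two. For a field $K$ with $r^-=1$, let $L_K$ be the kernel of $\hac$. It contains $\mathcal U_K$. Mazur and Rubin \cite{MR03} asked how the ``shadow line'' $\mathcal U_K$ varies with $K$. It is conjectured in \cite{BCMR} that infinitely many lines occur, and suggested that the line determines $K$.

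\begin{theorem}\label{shadow}\
\begin{itemize}
\item[(i)] The space $L_K$ is a line in $E(\QQ)\otimes\QQ_p$. So it is the shadow line whenever $\mathcal U_K\ne0$.
\item[(ii)] A given line equals $L_K$ for at most five fields $K$. If the line is spanned by a rational point, there is at most one such field.
\item[(iii)] If $E$ has root number $+1$, then $L_K$ takes infinitely many values as $K$ runs over the fields with $r^-=1$ in which $p$ and all primes of bad reduction split.
\end{itemize}
\end{theorem}

\begin{proof}
(i) follows from Theorem \ref{anti}(i).

For (ii), let $K_1,\dots,K_s$ be distinct fields giving the same line, and take $Q_j\in E(K_j)^-$ of infinite order. These points are independent, as in the proof of Theorem \ref{anti}(ii). Let $P_1,P_2\in E(\QQ)$ be independent. By Lemma \ref{local global}, there are algebraic points $x_{ij}$ above $(P_i,Q_j)$ such that the $j$-th column of $(\lambda(x_{ij}))$ is a non-zero equation for $L_{K_j}$. So this matrix has rank one. Theorem \ref{main} gives $\frac12\le\frac13+\frac1{s+1}$, that is, $s\le5$. If the line is spanned by a rational point, we apply Theorem \ref{main} to that point alone and obtain $s\le1$.

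For (iii), Bump, Friedberg and Hoffstein \cite{BFH} provide infinitely many $K$ with the stated splitting for which the twist has analytic rank one. For these, $r^-=1$ by the theorems of Gross-Zagier and Kolyvagin. Now apply (ii).
\end{proof}

\section{A conjecture of Schneider}

Schneider \cite{Sch} conjectured that the cyclotomic height on $E(\QQ)$ is non-degenerate. We record what Theorem \ref{main} gives for this pairing and for its two-variable version.

\subsection{The cyclotomic height}

\begin{theorem}\label{cyc}
Let $r$ be the rank of $E(\QQ)$. The cyclotomic height on $E(\QQ)\otimes\QQ_p$ has rank at least $(r-1)/2$. No point of infinite order in $E(\QQ)$ is orthogonal to two linearly independent points of $E(\QQ)$. In particular, if $r\ge2$, the height is not identically zero, and its kernel contains no rational point of infinite order.
\end{theorem}

\begin{proof}
The cyclotomic height over $\QQ$ is a non-zero multiple of the restriction of $\hcyc$, for any $K$. By Lemmas \ref{local global} and \ref{independent}, we may apply Theorem \ref{main} with families of sizes $(r,r)$ and $(2,1)$.
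\end{proof}

\subsection{The two-variable regulator}
Mazur and Rubin \cite[\S 4]{MR02} consider the discriminant of the two-variable height. Up to a constant, it is the homogeneous polynomial
$$R_p(E,K)=\det(X\hcyc+Y\hac)\in\QQ_p[X,Y].$$

\begin{theorem}\label{two}
Suppose that $r^+=r^-=1$, and that $E$ does not have complex multiplication by $K$. Then either $\hac$ is non-degenerate, or Schneider's conjecture holds both for $E$ and for its twist by $K$. In particular, $R_p(E,K)\ne0$.
\end{theorem}

\begin{proof}
Let $P\in E(K)^+$ and $Q\in E(K)^-$ have infinite order. We claim that they are independent. This is clear if $\End(E)=\ZZ$. Otherwise the Galois group acts on $P$, $\vartheta P$, $Q$ and $\vartheta Q$ through four distinct characters, which proves the claim.

Suppose that $\hac(P,Q)=0$. We apply Lemma \ref{local global} and Theorem \ref{main} with first family $P,Q$. Taking $P$ as the second family gives $\hcyc(P,P)\ne0$. Taking $Q$ instead gives $\hcyc(Q,Q)\ne0$. This proves the first assertion. The second follows because $R_p(E,K)$ is a non-zero multiple of
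\[
\hcyc(P,P)\,\hcyc(Q,Q)\,X^2-\hac(P,Q)^2\,Y^2.\qedhere
\]
\end{proof}

\end{document}
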